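# Hedgehogs and entropy of non-hyperbolic discrete holomorphic dynamical systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a germ of biholomorphism of $\mathbb C^n$ fixing the origin, such that $dF_O$ has an eigenvalue of modulus one. We shall prove that in the closure of every small neighbourhood $U$ of the origin there is either an invariant continuum joining the origin to $\partial U$, or an invariant compact set of positive entropy. Nothing is assumed about the Jordan form of $dF_O$, the arithmetic of its eigenvalues, or the higher order terms. It follows that, in every dimension, hyperbolicity is a topological property of holomorphic maps, both for fixed points and for chain recurrent compact sets. It also follows that a germ with finite orbits has a curve of periodic points through the origin. The main tool is a formula for the entropy of an arbitrary isolated invariant set in $\mathbb C^n$.

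## 0. Introduction

A fixed point is *hyperbolic* if the differential there has no eigenvalues of modulus one. Every other orbit then leaves a small neighbourhood of the point, in the future or in the past. For real-analytic maps this behaviour does not force hyperbolicity, as $x\mapsto x-x^3$ shows. In one complex variable it does. Near a fixed point with multiplier of modulus one there are overlapping Leau-Fatou petals, or a Siegel disk, or at least one of the invariant continua discovered by Pérez-Marco [P], the *hedgehogs*. It is natural to ask what remains of this in several variables, where Jordan blocks, resonances and small divisors can all occur together.

In this paper we shall give an answer valid for every germ of biholomorphism, in every dimension. A *complete orbit* of a map $F$ is a sequence $\{z^k\}_{k\in\mathbb Z}$ with $z^{k+1}=F(z^k)$. If $N$ is compact, $K(N)$ denotes the union of the complete orbits contained in $N$. When $K(N)$ lies in the interior of $N$ we say that $N$ is *isolating*, and that $K(N)$ is an *isolated invariant set*. Our main result is the following (see Theorem 3.1).

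**Theorem 0.1:** (Dichotomy Theorem) *Let $U\subset\mathbb C^n$ be a bounded open neighbourhood of the origin, and let $F$ be holomorphic and injective near $\overline U$, with $F(O)=O$. If $dF_O$ has an eigenvalue of modulus one, then at least one of the following holds:*

*(a) there is a compact connected set $H\subseteq\overline U$ such that $O\in H$, $F(H)=H$ and $H\cap\partial U\neq\emptyset$;*

*(b) the origin belongs to an isolated invariant set $K\subset U$ which has positive topological entropy and contains infinitely many cycles.*

Let us recall what is known. When $\mathrm{sp}(dF_O)=\{1\}$, most of the work concerns orbits converging to the origin. Hakim [H] constructed parabolic curves for generic germs tangent to the identity. Abate [A1] did the same for generic non-diagonalizable germs, after diagonalizing them by blow-ups, and then [A2] for all isolated fixed points in dimension two. Stable manifolds attached to formal invariant curves are constructed in [LRSV], and [Mo] proves a flower theorem for a class of germs fixing the coordinate hyperplanes; see [L] for a recent survey.

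Hedgehogs were obtained by Firsova, Lyubich, Radu and Tanase [FLRT], [LRT] for germs with exactly one eigenvalue of modulus one, where the center manifold is a real surface. Planar methods are not available when there are more such eigenvalues, and in particular when one of them has a non-trivial Jordan block. To our knowledge, it was not known in that generality whether a single non-trivial complete orbit must exist near the origin.

For $n=1$ case (b) cannot occur, and we recover the existence part of Pérez-Marco's theorem. For $n=2$ case (b) yields a Smale horseshoe. We do not know whether (a) always holds for small $U$. However, both cases give uncountably many complete orbits, and so the Grobman-Hartman theorem has a converse: *a germ of biholomorphism topologically conjugated to a hyperbolic one is hyperbolic* (Corollary 3.2). We shall also deduce that *a germ with finite orbits has an iterate with a curve of fixed points through the origin* (Corollary 3.3). This is due to Mattei and Moussu [MM] for $n=1$, and to Lisboa and Ribón [LR] for $n=2$.

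The proof of Theorem 0.1 uses neither normal forms nor blow-ups. If (a) fails, the origin lies in an isolated invariant set, and such sets turn out to be very constrained (see Theorem 2.4).

**Theorem 0.2:** (Entropy Theorem) *Let $K=K(N)\ne\emptyset$ be an isolated invariant set of a holomorphic map $F$ from an open subset of $\mathbb C^n$ to $\mathbb C^n$. Then:*

*(i) the number $d_q$ of fixed points of $F^q$ in $K$, counted with multiplicity, is finite, and the topological entropy of $F|_K$ is $h=\limsup_{q\to\infty}\frac1q\log d_q$;*

*(ii) $e^h$ is an algebraic integer, and it does not change under small holomorphic perturbations of $F$ on $N$;*

*(iii) if $h=0$, the chain recurrent set of $F|_K$ is a finite union of hyperbolic cycles; if $h>0$, then $K$ contains infinitely many cycles.*

This is a local counterpart of the theorem of Gromov [G] and Yomdin [Y] on compact Kähler manifolds. The entropy had been computed for polynomial-like maps [DS] and for Hénon-like maps [D], [DNS]. Here nothing is assumed about the shape of $N$.

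In Section 1 we count closed pseudo-orbits by means of proper holomorphic maps. In Section 2 we prove Theorem 0.2, and in Section 3 we prove Theorem 0.1 and its corollaries. In Section 4 we pass from fixed points to compact sets, and show that *a chain recurrent compact set is uniformly hyperbolic if and only if the map is expansive near it* (Theorem 4.1). Uniform hyperbolicity of such sets is therefore invariant under topological conjugacy. Bedford and Dujardin [BD] proved this invariance for dissipative polynomial automorphisms of $\mathbb C^2$.

Fatou's example [F] of a non-diagonalizable germ, $F(x,y)=(x+y,\,y+x^2)$, shows the role of the complex structure. Along a bounded complete orbit in $\mathbb R^2$ the coordinate $y$ is monotone. Hence $x$, and then $y$, tends to zero at both ends, and the orbit is the origin. In $\mathbb C^2$, instead, every neighbourhood of the origin contains a hedgehog or a horseshoe.

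## 1. Closed chains

In this section and in the next, $\Omega\subseteq\mathbb C^n$ is open and $F\colon\Omega\to\mathbb C^n$ is holomorphic, not necessarily injective. We write $B_r$ for the open Euclidean ball of radius $r$ centered at $O$. A *$\delta$-chain* is a sequence $\{z^k\}$, finite or not, such that $\|z^{k+1}-F(z^k)\|\le\delta$. It is *closed* if it is bi-infinite and periodic. A point of a compact invariant set $K$ is *chain recurrent* if, for every $\delta>0$, it lies on a closed $\delta$-chain contained in $K$.

If $N\subset\Omega$ is compact, then $K(N)$ is compact and $F(K(N))=K(N)$.

**Lemma 1.1:** *Let $V$ be an open neighbourhood of $K(N)$. There are $\delta>0$ and $m\ge1$ such that $z^0\in V$ for every $\delta$-chain $z^{-m},\dots,z^m$ contained in $N$.*

*Proof:* Otherwise for each $m$ there is a $(1/m)$-chain $z^{-m},\dots,z^m$ in $N$ with $z^0\notin V$. A diagonal argument gives a complete orbit in $N$ through a point outside $V$. ∎

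From now on $N$ is isolating, and $K=K(N)$. By the lemma we can fix $\delta>0$ and a compact set $N'\subset\operatorname{int}N$ such that

$$\text{every bi-infinite $\delta$-chain contained in $N$ is contained in $N'$.}\tag{1.1}$$

Set $B=B_\delta$. We shall consider closed chains with one jump in each period, and closed chains with a jump at each step. For the former, put

$$N_q=\{z\mid F^k(z)\in N\text{ for }0\le k<q\},\qquad \phi_q(z)=z-F^q(z),\qquad \Gamma_q=\{z\in N_q\mid \phi_q(z)\in B\}.$$

For the latter, put

$$\Phi_q(z^0,\dots,z^{q-1})=\bigl(z^k-F(z^{k-1})\bigr)_{k\in\mathbb Z/q\mathbb Z},\qquad \mathcal P_q=\{\mathbf z\in N^q\mid\Phi_q(\mathbf z)\in B^q\}.$$

Block elimination gives

$$\det (d\Phi_q)_{\mathbf z}=\det\bigl(I-dF_{z^{q-1}}\cdots dF_{z^0}\bigr).\tag{1.2}$$

We shall use two standard facts (see [C]).

- A proper holomorphic map from a non-empty open subset of $\mathbb C^m$ to a domain of $\mathbb C^m$ is onto. Its fibres are finite and have the same number of points, counted with multiplicity. This number is the *degree*, and a map of degree one is a biholomorphism. If the source is empty we say that the degree is zero.
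- (Rouché) In a continuous family of holomorphic maps from an open subset of $\mathbb C^m$ to $\mathbb C^m$, the number of zeros counted with multiplicity is constant, provided the zeros stay in a fixed compact set.

**Proposition 1.2:** *(i) The map $\phi_q$ has a finite number $d_q$ of zeros in $K$, counted with multiplicity. The sets $\Gamma_q$ and $\mathcal P_q$ are open, and $\phi_q\colon\Gamma_q\to B$ and $\Phi_q\colon\mathcal P_q\to B^q$ are proper maps of degree $d_q$.*

*(ii) If $G$ is holomorphic near $N$ and $\|G-F\|\le\delta$ on $N$, then $N$ is isolating for $G$, and the numbers $d_q$ are the same for $G$ and for $F$.*

*Proof:* (i) A point of $\Gamma_q$ or of $\mathcal P_q$ defines a closed $\delta$-chain in $N$, which by (1.1) lies in the interior of $N$. Hence these sets are open. The two maps are proper because $N_q$ and $N^q$ are compact. The zeros of both correspond to the fixed points of $F^q$ in $K$. The multiplicities agree: $z^0$ and the last $q-1$ components of $\Phi_q$ form a system of coordinates, and where these components vanish the first one equals $\phi_q(z^0)$.

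(ii) For $0\le t\le1$, a complete orbit of $F+t(G-F)$ in $N$ is a $\delta$-chain for $F$, and so it lies in $N'$. It then suffices to apply Rouché's theorem to the corresponding maps $\Phi_q$ on $(\operatorname{int}N)^q$. ∎

**Proposition 1.3:** *There are finitely many algebraic integers $\lambda_j$ and integers $m_j$ such that $d_q=\sum_j m_j\lambda_j^q$ for all $q\ge2$. The number $\beta=\limsup d_q^{1/q}$ is an algebraic integer, and if $\beta\le1$ then $\{d_q\}$ is bounded.*

*Proof:* Let $\psi$ be the characteristic function of $B$ divided by the volume of $B$. Since $\Phi_q$ has degree $d_q$,

$$d_q=\int_{N^q}|\det d\Phi_q|^2\prod_{k\in\mathbb Z/q\mathbb Z}\psi\bigl(z^k-F(z^{k-1})\bigr)\,dV.\tag{1.3}$$

Regard a complex matrix $A$ as an endomorphism of $\mathbb R^{2n}$. Let $R_\pm(A)$ be its actions on the even and odd parts $E_\pm$ of the complexified exterior algebra of $\mathbb R^{2n}$. They are multiplicative in $A$, and

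$$|\det(I-A)|^2=\operatorname{tr}R_+(A)-\operatorname{tr}R_-(A).$$

Define operators $L_\pm$ on $L^2(N,E_\pm)$ by

$$L_\pm u(z')=\int_N\psi\bigl(z'-F(z)\bigr)\,R_\pm(dF_z)\,u(z)\,dV(z).$$

Their kernels are bounded, so they are Hilbert-Schmidt. For $q\ge2$ the trace of $L_\pm^q$ is therefore the cyclic integral of the kernel, and (1.2) and (1.3) give $d_q=\operatorname{tr}L_+^q-\operatorname{tr}L_-^q$.

By Lidskii's theorem, $d_q=\sum_j m_j\lambda_j^q$, where the $\lambda_j$ are distinct and non-zero, the $m_j$ are non-zero integers, and $\sum_j|m_j||\lambda_j|^2<\infty$. Hence

$$\sum_{q\ge2}d_qt^q=\sum_j \frac{m_j\lambda_j^2t^2}{1-\lambda_jt}$$

extends meromorphically to $\mathbb C$, with poles exactly at the points $1/\lambda_j$. A power series with integer coefficients which extends meromorphically to $\mathbb C$ is rational (Borel), and the inverses of its poles are algebraic integers (Fatou). Finally $\beta=\max_j|\lambda_j|$, or $\beta=0$ if there are no poles. Since $d_q\ge0$, a non-zero $\beta$ is one of the $\lambda_j$ by Pringsheim's theorem. ∎

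*Remark 1.1:* The rationality can also be obtained from Conley index theory; see [Mr]. The use of the indices of all the iterates to study a fixed point which is an isolated invariant set goes back to the work of Le Calvez and Yoccoz [LY] on surface homeomorphisms.

The next lemma is due to Shub and Sullivan [SS].

**Lemma 1.4:** *Let $G$ be a holomorphic germ fixing $x\in\mathbb C^n$, and put $A=dG_x$.*

*(i) If no $j$-th root of unity different from $1$ is an eigenvalue of $A$, then the components of $\mathrm{id}-G^j$ and those of $\mathrm{id}-G$ generate the same ideal at $x$.*

*(ii) If $x$ is an isolated zero of $\mathrm{id}-G^j$ for all $j$, then its multiplicity is bounded independently of $j$.*

*Proof:* (i) Write $G(a)-G(b)=H(a,b)(a-b)$, with $H$ holomorphic and $H(x,x)=A$. Summing the differences $G^i-G^{i+1}$ we get $z-G^j(z)=M(z)\bigl(z-G(z)\bigr)$, where $M(x)=I+A+\dots+A^{j-1}$ is invertible.

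(ii) Let $e$ be a common multiple of the orders of the roots of unity in $\mathrm{sp}(A)$, and put $e'=\gcd(e,j)$. Part (i), applied to $G^{e'}$ with exponent $j/e'$, shows that the multiplicity for $G^j$ equals the one for $G^{e'}$. ∎

## 2. The entropy theorem

We keep the previous notations and assume $K\neq\emptyset$. We denote by $h$ the topological entropy of $F|_K$, which is finite because $F|_K$ is Lipschitz. A subset of $K$ is *$(q,\varepsilon)$-separated* if for any two distinct points $x,y$ in it there is $0\le k<q$ with $\|F^k(x)-F^k(y)\|>\varepsilon$. Constants denoted by $C$ do not depend on $q$.

The first inequality follows Gromov's use of the volume of the graph [G], with an estimate of Chern-Levine-Nirenberg type in place of cohomology.

**Proposition 2.1:** *We have $\beta\ge e^h$.*

*Proof:* Put $\Gamma_q'=\{z\in\Gamma_q\mid\|\phi_q(z)\|<\delta/2\}$, and define

$$\iota(z)=\bigl(z,F(z),\dots,F^{q-1}(z)\bigr)\in\mathbb C^{nq}.$$

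We claim that

$$\operatorname{vol}\iota(\Gamma_q')\le Cq^nd_q.\tag{2.1}$$

The function $u=\|\iota\|^2$ is plurisubharmonic on $\Gamma_q$, and $0\le u\le Cq$. The volume in (2.1) is a fixed multiple of $\int_{\Gamma'_q}(dd^cu)^n$. Choose smooth functions $\chi_0,\dots,\chi_n\colon B\to[0,1]$ with compact support, such that $\chi_0=1$ on $B_{\delta/2}$ and $\chi_{j+1}=1$ on the support of $\chi_j$. Setting $\omega=dd^c\|w\|^2$, we have $dd^c\chi_j\le C\chi_{j+1}\omega$. Put

$$I_j=\int_{\Gamma_q}(\chi_j\circ\phi_q)\,(dd^cu)^{n-j}\wedge\phi_q^*\omega^j.$$

Since $\phi_q$ is proper, we can integrate by parts:

$$I_j=\int_{\Gamma_q}u\;\phi_q^*(dd^c\chi_j)\wedge(dd^cu)^{n-j-1}\wedge\phi_q^*\omega^j\le Cq\,I_{j+1}.$$

As $I_n\le Cd_q$, this proves (2.1).

Now take $\varepsilon<\delta/8$ so small that $x\in K$ and $\|z-x\|\le\varepsilon$ imply $z\in N$ and $\|F(z)-F(x)\|<\delta/8$. Let $x\in K$ satisfy $\|\phi_q(x)\|<\delta/4$. In the Euclidean ball of center $\iota(x)$ and radius $\varepsilon/2$, the equations $z^{k+1}=F(z^k)$, for $0\le k\le q-2$, define a closed $n$-dimensional submanifold. It is contained in $\iota(\Gamma'_q)$. By Lelong's inequality [C], its volume is at least $\pi^n(\varepsilon/2)^{2n}/n!$, whatever the dimension of the ambient space. The balls associated to $(q,\varepsilon)$-separated points are disjoint. Therefore (2.1) gives

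$$\operatorname{card}S\le C\varepsilon^{-2n}q^nd_q\tag{2.2}$$

for every $(q,\varepsilon)$-separated set $S\subseteq\{x\in K\mid\|\phi_q(x)\|<\delta/4\}$.

Let $\mu$ be an ergodic invariant probability measure on $K$, with entropy $h_\mu$, and let $\eta>0$. Choose a Borel set $D\subseteq K$ of diameter less than $\delta/4$ with $\mu(D)>0$, and put $c=\mu(D)^2/4$. By the ergodic theorem, $\mu\bigl(D\cap F^{-q}(D)\bigr)\ge2c$ for infinitely many $q$.

By the Brin-Katok theorem [BK], if $\varepsilon$ is small enough there is a set $A\subseteq K$ with $\mu(A)>1-c$ such that, for all $x\in A$ and all $q$ larger than some $q_0$,

$$\mu\{y\in K\mid \|F^k(y)-F^k(x)\|\le\varepsilon\text{ for }0\le k<q\}\le e^{-q(h_\mu-\eta)}.$$

(This is trivial when $h_\mu=0$.) Thus, for infinitely many $q$, a maximal $(q,\varepsilon)$-separated subset of $A\cap D\cap F^{-q}(D)$ has at least $c\,e^{q(h_\mu-\eta)}$ points. Then (2.2) yields $\beta\ge e^{h_\mu-\eta}$, and the variational principle ends the proof. ∎

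For the opposite inequality we need Yomdin's theorem [Y] in its local form:

*Let $f$ be a $C^\infty$ self-map of a compact Riemannian manifold, $Y$ a compact $C^\infty$ submanifold, and $\eta>0$. There are $\varepsilon>0$ and $C$ with the following property. If $Y'\subseteq Y$ is a Borel set and $\operatorname{diam}f^k(Y')\le2\varepsilon$ for $0\le k\le q$, then the $(\dim Y)$-dimensional volume of $f^q(Y')$, counted with multiplicity, is at most $Ce^{\eta q}$.*

**Proposition 2.2:** *We have $\beta\le e^h$.*

*Proof:* Multiplying by a cut-off function equal to $1$ near $N$, we can regard $F$ as a $C^\infty$ self-map of a large flat torus $T$. Fix $\eta>0$, and let $\varepsilon$ be given by Yomdin's theorem for the map $\mathrm{id}\times F$ of $T\times T$ and for the diagonal.

By the definition of entropy there are $l\ge1$ and a set $S\subseteq K$, with at most $e^{l(h+\eta)}$ points, such that $K$ is covered by the open sets

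$$V_x=\{z\mid\|F^k(z)-F^k(x)\|<\varepsilon/2\text{ for }0\le k<l\},\qquad x\in S.$$

By Lemma 1.1 there is $m$ such that $F^k(z)\in\bigcup_xV_x$ whenever $z\in N_q$ and $m\le k<q-m$.

For each time $k=m,\,m+l,\,m+2l,\dots$ in this range, record a set $V_x$ containing $F^k(z)$. For each of the at most $2m+1$ times in $[0,q]$ outside this range, record a set containing $F^k(z)$ in a fixed finite cover of $T$ by open sets of diameter less than $\varepsilon$. In this way $N_q$ is covered by at most $Ce^{q(h+\eta)}$ Borel sets, whose images under $F^k$ have diameter at most $\varepsilon$ for $0\le k\le q$.

By Yomdin's theorem, the graph of $F^q$ over $\Gamma_q$ then has volume at most $Ce^{q(h+2\eta)}$. The linear map $(z,z')\mapsto z-z'$ sends this graph to $B$ with degree $d_q$. Hence $d_q\operatorname{vol}(B)\le 2^nCe^{q(h+2\eta)}$, and $\eta$ was arbitrary. ∎

**Proposition 2.3:** *Assume that $d_q\le d$ for all $q$. Then:*

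*(i) every cycle in $K$ is hyperbolic;*

*(ii) $K$ contains at most $d$ periodic points, and no other chain recurrent points.*

*Proof:* (i) Let $x\in K$ have period $l$, and suppose that $A=d(F^l)_x$ has an eigenvalue $\lambda$ of modulus one. Choose a polynomial map $Q$ vanishing on the cycle, with $dQ_x=dF_x$ and with $dQ=0$ at the other points of the cycle. Then $F_s=F+sQ$ has the same cycle, and $d(F_s^l)_x=(1+s)A$. By Proposition 1.2, for small $s\in\mathbb C$ the map $F_s$ has the same numbers $d_q$ as $F$.

The primitive roots of unity of prime order greater than $d$ are dense in the circle. So we can fix a small $s$ and a prime $p>d$ such that $(1+s)\lambda$ is a primitive $p$-th root of unity, while $1$ is not an eigenvalue of $(1+s)A$. Then $x$ is a simple zero of $\mathrm{id}-F_s^l$. It is a multiple zero of $\mathrm{id}-F_s^{lp}$, isolated by Proposition 1.2.

Take $s'\neq s$ very close to $s$. Now $x$ is a simple zero of $\mathrm{id}-F_{s'}^{lp}$. By Rouché's theorem $F_{s'}^{lp}$ has another fixed point $y$ close to $x$, whose orbit lies in $N$, while $x$ is the only fixed point of $F_{s'}^l$ nearby. Since $p$ is prime, $y$ has exact period $p$ under $F^l_{s'}$. Thus $d_{lp}\ge p>d$, a contradiction.

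(ii) Any finite set of periodic points is fixed by some iterate, so there are at most $d$ of them. Suppose that $x\in K$ is chain recurrent and not periodic. Choose a polynomial $P$ vanishing at the periodic points of $K$, with $P(x)\ne0$ and $|P|\le1$ on $N$.

Given $0<\eta<\delta$, take a closed $\eta$-chain in $K$ starting at $x$, of period $q$. It is a point $\mathbf x\in\mathcal P_q$; in particular $e=d_q\ge1$. For $\mathbf w\in B^q$ write

$$\prod_{\Phi_q(\mathbf z)=\mathbf w}\bigl(t-P(z^0)\bigr)=t^e+a_1(\mathbf w)t^{e-1}+\dots+a_e(\mathbf w),$$

where the points $\mathbf z\in\mathcal P_q$ are repeated according to multiplicity. The $a_j$ are holomorphic, they satisfy $|a_j|\le\binom ej$, and they vanish at $\mathbf w=O$.

Put $\mathbf w=\Phi_q(\mathbf x)$. The Schwarz lemma, applied to $\zeta\mapsto a_j(\zeta\mathbf w)$ on the disk $|\zeta|<\delta/\eta$, gives $|a_j(\mathbf w)|\le\binom ej\eta/\delta$. Since $P(x)$ is a root of the polynomial above,

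$$|P(x)|^d\le|P(x)|^e\le2^d\eta/\delta.$$

This bound does not involve $q$. Letting $\eta\to0$ we get $P(x)=0$, a contradiction. ∎

We can now prove Theorem 0.2.

**Theorem 2.4:** (Entropy Theorem) *Let $N$ be isolating for $F$, with $K=K(N)\neq\emptyset$. Then $e^h=\limsup d_q^{1/q}$. This number is an algebraic integer, and it is the same for every holomorphic map $G$ with $\|G-F\|\le\delta$ on $N$. If $h=0$, the chain recurrent set of $F|_K$ is a finite union of hyperbolic cycles. If $h>0$, then $K$ contains infinitely many cycles.*

*Proof:* Propositions 2.1 and 2.2 give $e^h=\beta$, which is an algebraic integer by Proposition 1.3. By Proposition 1.2 the numbers $d_q$ are the same for $G$. They are not all zero, so the invariant set of $G$ in $N$ is not empty, and its entropy is again $\log\beta$.

If $h=0$, then $\{d_q\}$ is bounded by Proposition 1.3, and Proposition 2.3 applies. If $K$ contains only finitely many cycles, then $\{d_q\}$ is bounded by Lemma 1.4.(ii), and so $h=0$. ∎

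## 3. Hedgehogs

We now come to the main result.

**Theorem 3.1:** (Dichotomy Theorem) *Let $U\subset\mathbb C^n$ be a bounded open neighbourhood of the origin, and let $F$ be holomorphic and injective near $\overline U$, with $F(O)=O$. Assume that $dF_O$ has an eigenvalue of modulus one. Let $H$ be the connected component of $K(\overline U)$ containing $O$. Then $F(H)=H$. If $H\cap\partial U=\emptyset$, then $O$ belongs to an isolated invariant set $K\subset U$ with positive entropy and infinitely many cycles.*

*Proof:* The map $F$ is a homeomorphism of $K(\overline U)$ fixing $O$, and so $F(H)=H$.

Assume $H\cap\partial U=\emptyset$. A component of a compact metric space is the intersection of the open and closed sets containing it. Hence there is an open and closed subset $V$ of $K(\overline U)$ with $H\subseteq V\subset U$. Choose a compact neighbourhood $N\subset U$ of $V$ disjoint from $K(\overline U)\setminus V$. Then

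$$K(N)\subseteq K(\overline U)\cap N=V\subset\operatorname{int}N.$$

So $K=K(N)$ is an isolated invariant set containing a non-hyperbolic fixed point. By Theorem 2.4 it has positive entropy and infinitely many cycles. ∎

*Remark 3.1:* By Ruelle's inequality, applied to $F$ and to $F^{-1}$, an ergodic measure of positive entropy has both a positive and a negative Lyapunov exponent. This is impossible for $n=1$, and so in that case $H$ always reaches $\partial U$. For $n=2$ such a measure has no zero exponents. Katok's theorem [K] then gives, in case (b) of Theorem 0.1, a transverse homoclinic point, and hence a horseshoe, in $U$.

*Remark 3.2:* Case (b) is stable. By Theorem 2.4, every holomorphic map close to $F$ has an invariant set in $U$ with the same positive entropy.

*Remark 3.3:* The set $H$ also reaches $\partial U$ when $F$ is the time-one map of a holomorphic vector field $X$ vanishing at $O$, and $U$ is small. Indeed, let $K\subset U$ be an isolated invariant set. For small complex $t$ the map $\exp(tX)$ sends complete orbits in $K$ to nearby complete orbits, and thus preserves $K$. The complex trajectories through $K$ are then bounded entire curves, hence constant. So $F|_K=\mathrm{id}$, and case (b) is excluded.

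**Corollary 3.2:** *For a germ of biholomorphism $F$ of $(\mathbb C^n,O)$ the following are equivalent:*

*(i) $dF_O$ has no eigenvalues of modulus one;*

*(ii) $F$ is topologically conjugated to a hyperbolic linear map;*

*(iii) some neighbourhood of the origin contains no complete orbit except the origin;*

*(iv) some neighbourhood of the origin contains at most countably many complete orbits.*

*Proof:* The implication (i)⇒(ii) is the Grobman-Hartman theorem, and (ii)⇒(iii)⇒(iv) are clear. A continuum with more than one point is uncountable, and so is a compact invariant set of positive entropy. Therefore (iv)⇒(i) follows from Theorem 3.1. ∎

Let $F$ be injective on a neighbourhood $U$ of the origin. The *orbit in $U$* of a point is obtained by applying $F$ and $F^{-1}$ as long as one remains in $U$. The germ $F$ has *finite orbits* if $U$ can be chosen so that all these orbits are finite sets. This condition arises for the holonomy of foliations with closed leaves [MM].

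**Corollary 3.3:** *Let $F$ be a germ of biholomorphism of $(\mathbb C^n,O)$ with finite orbits. Then some iterate of $F$ fixes pointwise a germ of analytic curve through the origin. In particular, some eigenvalue of $dF_O$ is a root of unity.*

*Proof:* Take $U$ open as in the definition. Let $X_q$ be the set of fixed points of $F^q$ whose cycle lies in $U$; it is an analytic subset of an open set. For $z\in X_q$ all eigenvalues of $d(F^q)_z$ have modulus one. Otherwise the strong stable or strong unstable manifold of $z$ would contain a point with infinite orbit in $U$.

Let $t^n+c_1t^{n-1}+\dots+c_n$ be the characteristic polynomial of $d(F^q)_z$, and put $c_0=1$. Since the roots lie on the unit circle, $\overline{c_j}=c_{n-j}/c_n$ on $X_q$. Thus $c_j$ and $\overline{c_j}$ are both holomorphic on $X_q$, and the eigenvalues are locally constant there.

Let $N\subset U$ be a closed ball centered at the origin. Every point of $K(N)$ is periodic, so every ergodic measure is carried by a cycle, and the entropy is zero. The origin is not hyperbolic, and Theorem 3.1 gives a continuum $H\subseteq K(N)$ joining $O$ to $\partial N$.

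Let $Z_q$ be the set of points $z\in X_q\cap K(N)$ such that no eigenvalue of $d(F^q)_z$ is a root of unity different from $1$. It is open and closed in the compact set $X_q\cap K(N)$. We have $Z_q\subseteq Z_{jq}$ for all $j$, and $Z_q$ is open in $Z_{jq}$ by Lemma 1.4.(i). Every periodic point in $K(N)$ belongs to some $Z_{k!}$. Hence $K(N)$ is the disjoint union of the compact sets $Z_1$ and $Z_{(k+1)!}\setminus Z_{k!}$, for $k\ge1$.

By Sierpiński's theorem [E, Theorem 6.1.27], a continuum covered by countably many disjoint closed sets is contained in one of them. So $H\subseteq X_{k!}$ for some $k$, and the analytic set $X_{k!}$ has positive dimension at the origin. ∎

## 4. Expansive sets

In this section $F$ is an injective holomorphic map from an open subset of a complex manifold $M$ into $M$, and $\Lambda$ is a compact set with $F(\Lambda)=\Lambda$. Distances and chains refer to any Hermitian metric.

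The set $\Lambda$ is *hyperbolic* if $TM|_\Lambda$ is the direct sum of two invariant subbundles, contracted at a uniform exponential rate by $dF$ and by $dF^{-1}$ respectively. It is *chain recurrent* if all its points are chain recurrent for $F|_\Lambda$. We say that $F$ is *expansive near $\Lambda$* if there are an open neighbourhood $W$ of $\Lambda$ and $c>0$ such that two complete orbits in $W$ which stay at distance at most $c$ at all times coincide.

**Theorem 4.1:** *A chain recurrent compact set $\Lambda$ is hyperbolic if and only if $F$ is expansive near $\Lambda$.*

*Proof:* Every diffeomorphism is expansive near a hyperbolic set [KH, Section 6.4]. For the converse, let $W$ and $c$ be as above.

Translating finitely many charts, attach to each $x\in\Lambda$ a holomorphic chart $\kappa_x$ with $\kappa_x(O)=x$. These charts are defined on a fixed ball and are uniformly bi-Lipschitz. Fix $r>0$ so small that:

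- the sets $\kappa_x(\overline B_r)$ have diameter at most $c$, and lie in a fixed compact subset of $W$;
- $\kappa_y^{-1}\circ F\circ\kappa_x$ is defined near $\overline B_r$ whenever $y\in\Lambda$ is within distance $r$ of $F(x)$.

To an $\eta$-chain $\{x^k\}\subseteq\Lambda$, with $\eta\le r$, we associate the maps $F_k=\kappa_{x^{k+1}}^{-1}\circ F\circ\kappa_{x^k}$.

We claim that there are $\eta,\delta>0$ such that, for every bi-infinite $\eta$-chain in $\Lambda$ and every sequence $\{\zeta^k\}\subset\overline B_r$,

$$\|\zeta^{k+1}-F_k(\zeta^k)\|\le\delta\ \text{ for all }k\quad\Longrightarrow\quad\|\zeta^k\|\le r/2\ \text{ for all }k.\tag{4.1}$$

If not, take counterexamples with $\eta,\delta\to0$, shifted so that $\|\zeta^0\|>r/2$. Along a subsequence, $\{x^k\}$ and $\{\kappa_{x^k}(\zeta^k)\}$ converge to two distinct complete orbits in $W$ staying at distance at most $c$. This is impossible, and (4.1) is proved. Decreasing $\eta$, we also assume $\|F_k(O)\|\le\delta/2$.

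Now take a closed $\eta$-chain in $\Lambda$, of period $q$, and put

$$\Phi(\zeta^0,\dots,\zeta^{q-1})=\bigl(\zeta^{k}-F_{k-1}(\zeta^{k-1})\bigr)_{k\in\mathbb Z/q\mathbb Z},\qquad\mathcal P=B_r^q\cap\Phi^{-1}(B_\delta^q).$$

The set $\mathcal P$ contains $O$, and $\Phi\colon\mathcal P\to B_\delta^q$ is proper by (4.1). Therefore $\Phi$ has a zero. Two zeros would give two periodic orbits in $W$ staying at distance at most $c$, so the zero is unique.

The corresponding fixed point of $F^q$ satisfies condition (iii) of Corollary 3.2, again by expansivity. It is therefore hyperbolic, and the zero is simple by the computation (1.2). Thus $\Phi$ has degree one and is a biholomorphism.

We apply the Cauchy estimates to $\Phi^{-1}$ along the complex lines through $\Phi(O)$. For every $q$-periodic sequence of vectors $\{v^k\}$ this gives

$$\max_k\|v^k\|\le\frac{2r}{\delta}\,\max_k\|v^{k+1}-d(F_k)_Ov^k\|.\tag{4.2}$$

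The constant depends neither on the chain nor on $q$.

Fix $x\in\Lambda$. For every $L$ there is a closed $\eta$-chain in $\Lambda$ containing, within one period, the segment $F^{-L}(x),\dots,F^L(x)$. To obtain it, take a much finer closed chain through $F^{-L}(x)$, repeated so that its period exceeds $2L+1$, and replace its first $2L+1$ points by the true orbit.

Consider the space of bounded sequences $v=\{v^k\}$, with $v^k\in T_{F^k(x)}M$, endowed with the supremum norm. On it define $(Dv)^k=v^k-dF(v^{k-1})$.

If $Dv=0$, apply (4.2), read in the charts, to the sequence equal to $(1-|k|/L)v^k$ for $|k|\le L$ and to zero in the rest of the period. This gives $\|v^0\|\le C\|v\|/L$ for every $L$, and so $v=0$. On the other hand, given a bounded sequence $e$, (4.2) allows us to solve $(Dv)^k=e^k$ for $|k|<L$, with a bound independent of $L$. We can then pass to the limit along a subsequence. Hence $D$ is invertible, and $\|D^{-1}\|\le C_0$ with $C_0$ independent of $x$.

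Let $E^s_x$ and $E^u_x$ be the spaces of vectors in $T_xM$ with bounded forward and backward orbit, respectively. They are invariant, and $E_x^s\cap E^u_x=\{0\}$ because $D$ is injective. Given $\xi\in T_xM$, let $g$ be the bounded sequence with $(Dg)^0=\xi$ and $(Dg)^k=0$ for $k\neq0$. Then $\xi=g^0-dF(g^{-1})$, with $g^0\in E_x^s$ and $dF(g^{-1})\in E^u_x$. Thus $T_xM=E_x^s\oplus E_x^u$.

Finally, put $a_k=e^{\gamma\min(|k|,L)}$, with $\gamma>0$. Then

$$\|ag\|\le C_0\|D(ag)\|\le C_0\bigl(e^\gamma\|\xi\|+(e^\gamma-1)\|ag\|\bigr).$$

Choose $\gamma$ with $C_0(e^\gamma-1)\le1/2$, and let $L\to\infty$. We obtain $\|g^k\|\le2C_0e^{\gamma}e^{-\gamma|k|}\|\xi\|$. If $\xi\in E^s_x$ then $g^k=d(F^k)\xi$ for $k\ge0$. If $\xi\in E^u_x$ then $g^k=-d(F^k)\xi$ for $k<0$. These are the required uniform estimates, and they imply that the splitting is continuous. ∎

*Remark 4.1:* The passage from (4.2) to hyperbolicity is a classical argument going back to Perron; compare [OPT], where hyperbolicity is deduced from Lipschitz shadowing of closed chains. What is special to holomorphic maps is that expansivity alone gives both the shadowing and the Lipschitz constant.

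**Corollary 4.2:** *(i) Assume that $F$ is topologically conjugated near $\Lambda$ to a $C^1$ diffeomorphism, by a homeomorphism sending $\Lambda$ onto a chain recurrent hyperbolic set. Then $\Lambda$ is hyperbolic.*

*(ii) The chain recurrent set of an expansive automorphism of a compact complex manifold is hyperbolic. If the automorphism is also topologically transitive, or preserves a volume, then it is Anosov.*

*Proof:* (i) Chain recurrence and expansivity near a compact set are preserved by topological conjugacies, so Theorem 4.1 applies.

(ii) The restriction of a homeomorphism of a compact metric space to its chain recurrent set is chain recurrent [Co], so Theorem 4.1 applies again. In the transitive case and in the volume preserving case, that set is the whole manifold. ∎
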